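\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jet}{\mathbf j}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

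\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Points on random curves over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rational and integral points of curves with random coefficients in a global function field. Using jet differentials, we show that on almost all members of a suitable family, the cotangent sequence of the family nearly splits along every point. We deduce that almost all plane curves of a given degree $d\geq 4$ have no rational point. In odd characteristic, almost all hyperelliptic curves of a given genus $g\geq 2$ have no rational point, apart from the point at infinity of the odd degree model. These are the function field forms of the conjecture of Poonen and Voloch for plane curves and of the conjecture of Poonen and Stoll. In characteristic at least $5$, we also show that almost all elliptic curves have no integral point. All exceptional sets are bounded with a power saving, and there is no condition on the size of the field of constants.
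\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over a finite field $\bF=\bF_q$, let $K$ be its function field, and let $S$ be a finite non-empty set of places. One obtains a random curve over $K$ by choosing the coefficients of an equation in a box. Precisely, if $V$ is an affine space whose coordinates $f_1,\dots,f_N$ have positive integer weights $w_1,\dots,w_N$, and $D$ is a divisor on $C$, we set
\[
V(D):=\prod_{i=1}^N H^0\big(C,\cO(w_iD)\big).
\]
For $K=\bF_q(t)$ and $D=h\cdot\infty$, this is the set of tuples of polynomials with $\deg f_i\leq w_ih$. We say that a property holds for \emph{almost all} $f$ if there is an $\eta>0$ such that, for every $D$ supported on $S$ of large enough degree $h$, it fails for a proportion at most $q^{-\eta h}$ of $V(D)$.

A random hyperbolic curve is expected to have only the points forced by the shape of its equation. Over $\bQ$ this has been conjectured for plane curves \cite{PV}, for hyperelliptic curves \cite{PS}, and for integral points on elliptic curves (see \cite[Section~1]{Alp}). In this article we prove the three statements over $K$. They follow from a single inequality. To state it, let $\cX\to V$ be a family of curves with a possibly empty section at infinity $\Sigma$, and let $\cK$ be its relative log canonical bundle. A point $P$ of a fibre $\cX_f$ has a height $\kappa(P)=\deg P^*\cK$, and we write $\lambda(P)$ for the largest degree of a line subbundle of $P^*\Omega_\cX(\log\Sigma)$.

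\begin{theorem}[See Theorem~\ref{thm:main} for a precise version]
Let $\cX\to V$ be an admissible family and let $\eps>0$. For almost all $f$, every $S$-integral point $P$ of $\cX_f\setminus\Sigma$ satisfies
\[
\lambda(P)\geq(1-\eps)\,\kappa(P).
\]
\end{theorem}

\begin{remark}
If $P$ comes from a section of $\cX\to V$, the conormal bundle of that section is a subbundle of degree $\kappa(P)$ when $\Sigma$ is empty. The theorem says that, to first order and up to a small error, every point of a random fibre looks like this.
\end{remark}

In each of the families below, explicit vector fields show that $\lambda(P)/\kappa(P)$ is bounded away from $1$. Almost all fibres therefore have no points.

\subsection{Plane curves}
Poonen and Voloch \cite{PV} conjectured that, for $d>n+1$, the hypersurfaces of degree $d$ in $\bP^n_\bQ$ with a rational point have density zero. We settle the case $n=2$ over every global function field.

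\begin{theorem}\label{thm:plane}
Let $d\geq4$, and give weight $1$ to the coefficients of a ternary form of degree $d$. Almost all such forms have no zero in $\bP^2(K)$.
\end{theorem}

The closest geometric result is due to Mourougane \cite{Mou}. He proved that the sections of a general, sufficiently moving, complex family of hypersurfaces of large degree lie in a proper closed subset.

\subsection{Hyperelliptic curves}
Building on work of Bhargava and Gross \cite{BG}, Poonen and Stoll \cite{PS} showed that the proportion of odd degree hyperelliptic curves over $\bQ$ with a single rational point tends to $1$ as the genus tends to infinity. They conjectured that it equals $1$ for each $g\geq2$. Bhargava \cite{Bha} proved the corresponding large genus theorem in even degree, and Bhargava, Shankar and Wang \cite{BSW} extended it to global fields. Selmer averages over function fields are also studied in \cite{Dao}. For a fixed genus, these methods leave a positive proportion of the curves undecided.

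\begin{theorem}\label{thm:hyper}
Let $q$ be odd and $g\geq2$.
\begin{enumerate}
\item Give $a_i$ the weight $2i$. On almost all curves $y^2=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1}$, the only $K$-point is the point at infinity.
\item Give weight $1$ to the coefficients of a binary form $f$ of degree $2g+2$. Almost all curves $y^2=f(x_0,x_1)$ have no $K$-point.
\end{enumerate}
\end{theorem}

\subsection{Integral points on elliptic curves}
Over $\bQ$, Alp\"oge \cite{Alp} proved that the average number of integral points is bounded, and Browning and Chan \cite{BC} obtained density zero results for quadratic twists. Over function fields, bounds for the number of integral points on an individual curve are given in \cite{Sed}. We show:

\begin{theorem}\label{thm:elliptic}
Let $q$ be prime to $6$, and give $A$ and $B$ the weights $4$ and $6$. For almost all $(A,B)$, the equation $y^2=x^3+Ax+B$ has no solution in $S$-integers.
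\end{theorem}

Our arguments use derivations of $K$ and say nothing about number fields. We have not tried to compute the exponents $\eta$.

\subsection{Outline}
Section~\ref{sec:prelim} introduces admissible families and recalls some facts about jets. In Section~\ref{sec:module} we construct a module of jet differentials. The main theorem is stated in Section~\ref{sec:statement} and proved in Section~\ref{sec:proof}. We apply it to rational points in Section~\ref{sec:rational} and to integral points in Section~\ref{sec:integral}. Two elementary estimates are deferred to Appendix~\ref{sec:estimates}.

\subsection{The proof strategy for the main theorem}
One could try to bound the height of $P$ and then count points on the variety of pairs $(f,P)$. B\'ezout's bound for the degree of that variety is exponential in $h$, so this gives no information when $q$ is small. We use an auxiliary function instead.

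Cut $V(D)$ into congruence classes modulo a divisor $G$ of degree slightly less than $h$. For most classes we find a jet differential $\omega$, of bounded degree in the jets of $f$, which is integral on the whole class and takes values in $\cK^{-s}$. For most $f$ in the class, $\omega$ vanishes to order at most $(1+\eps)s$ at the jet of any point $P$. Its first non-zero Taylor coefficient there produces a line subbundle of degree about $\kappa(P)$ in the cotangent bundle, with poles along $G$. Finally we vary $G$, show that the subbundle does not move, and conclude that the poles are not there.

Differentiating jet differentials along a family is the method of Siu \cite{Siu}, which builds on work of Clemens, Ein and Voisin \cite{Cle,Ein,Voi}. The use of the cotangent sequence to bound heights goes back to Grauert \cite{Gra}. Our count of jet differentials is a variant of that of Green and Griffiths \cite{GG}. It uses the probabilistic point of view of Demailly \cite{Dem} and, as in Cadorel's algebraic proof \cite{Cad}, a filtration by line bundles on a modification. Choosing one auxiliary function per congruence class is an idea from the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}.

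\setcounter{tocdepth}{1}
\tableofcontents

\section{Families, jets, and Taylor expansions}\label{sec:prelim}

For a place $v$ of $K$ we write $\cO_v\subset K$ for its local ring, $\bF_v$ for its residue field and $\varpi$ for a uniformiser. The coefficient of $v$ in a divisor $D$ is $D_v$, and $g_C$ is the genus of $C$. Degrees and dimensions are taken over $\bF$.

\subsection{Admissible families}
The weights define an action of $\Gm$ on $V$. A section $\sigma$ of an equivariant sheaf has \emph{weight} $w$ if $c^*\sigma=c^w\sigma$ for $c\in\Gm$.

\begin{definition}\label{def:family}
An \emph{admissible family} consists of a smooth connected $\bF$-variety $\cX$, a $\Gm$-equivariant projective morphism $\pi\colon\cX\to V$, and a divisor $\Sigma\subset\cX$ which is empty or the image of an equivariant section, such that:
\begin{enumerate}
\item the generic fibre is a smooth geometrically connected curve;
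\item outside a closed subset of codimension at least two in $V$, the geometric fibres are reduced curves with planar singularities;
\item the line bundle $\cK=\omega_\cX(\Sigma)\otimes\pi^*\omega_V^{-1}$ is $\pi$-ample, and is generated outside $\Sigma$ by global sections of negative weight.
\end{enumerate}
\end{definition}

We fix such a family until the end of Section~\ref{sec:proof}. Let $\fc\subset\cO_\cX$ be the ideal generated by the $N\times N$ minors of $d\pi$. Its zero set is disjoint from $\Sigma$. We also fix a non-zero homogeneous $\Delta\in\bF[V]$ whose pullback lies in $\fc$.

\subsection{Jet spaces}
The jet space $J_kW$ of a smooth variety $W$ parameterises its points with values in truncated power series modulo $\theta^{k+1}$. A function $y$ on $W$ gives functions $y^{(j)}$ on $J_kW$ by the rule $y(\theta)=\sum_{j=0}^ky^{(j)}\theta^j$.

Suppose that $W$ carries a smooth divisor with local equation $z$. The \emph{logarithmic jet space} \cite{Nog} is obtained by replacing the coordinates $z^{(j)}$, $j\geq1$, with $z^{(j)}/z^{(0)}$. It is smooth and affine over $W$, it equals $J_kW$ outside the divisor, and it is functorial for morphisms of pairs. A jet with coefficients in a domain defines a point of the logarithmic jet space as soon as $z(\theta)$ is a non-zero element of that domain times a unit. The same definitions apply relative to a base.

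We write $\cX_k$ for the logarithmic jet space of $(\cX,\Sigma)$, and
\[
V_k:=J_kV=\Spec R,\qquad R=\bF\big[f_i^{(j)}\mid 1\leq i\leq N,\ 0\leq j\leq k\big].
\]
The ring $R$ is graded by giving $f_i^{(j)}$ the weight $w_i$. The group $J_k\Gm$ acts on $\cX_k$ and $V_k$.

\subsection{Taylor expansions}
Choose a separating element $t\in K$. Enlarging $S$ only strengthens our theorems, so we assume that $t$ defines an \'etale map $C\setminus S\to\bA^1$. There is a unique morphism of $\bF$-algebras
\[
\jet\colon K\lra K[\theta]/(\theta^{k+1})
\]
which is the identity modulo $\theta$ and sends $t$ to $t+\theta$. It sends $K$-points of an $\bF$-variety to $K$-points of its jet space. From now on, polynomials in $\theta$ are read modulo $\theta^{k+1}$.

\begin{lemma}\label{lem:taylor}
\begin{enumerate}
\item Let $v\notin S$. Then $\jet(\cO_v)\subset\cO_v[\theta]$ and $\jet(\varpi^{b+k})\in\varpi^b\cO_v[\theta]$ for $b\geq0$. The induced map $\cO_v/\varpi^{k+1}\to\bF_v[\theta]$ is bijective.
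\item Let $v\in S$, and let $\jet_v$ be $\jet$ followed by $\theta\mapsto\varpi^c\theta$. If the integer $c$ is large enough, then $\jet_v(x)/x\in1+\theta\cO_v[\theta]$ for all $x\in K^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $t$ is \'etale at $v$. Hence $\jet$ preserves integrality, and the coefficient of $\theta$ in $\jet(\varpi)$ is a unit. The second assertion follows by expanding a power. The map to $\bF_v[\theta]$ is surjective on residue fields and on cotangent spaces, so it is surjective, and the two sides have the same cardinality.

In the second case, $\cO_v$ is a localisation of a finitely generated algebra. For $c$ large, $\jet_v$ therefore maps $\cO_v$ into $\cO_v[\theta]$, and $\jet_v(\varpi)/\varpi$ is integral. This proves the claim for units and for $\varpi$, and the claim is multiplicative.
\end{proof}

As in \cite{Poo}, the jets of the sections of an ample enough line bundle are equidistributed. We use this in the following form.

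\begin{lemma}\label{lem:SZ}
Let $v\notin S$ have degree $r$, and let $D'$ be a divisor with $D'_v=0$ and $\deg D'\geq(k+1)r+2g_C$. Let $f^*\in V(\cO_v)$, and let $\phi\in R\otimes\cO_v$ have non-zero reduction. The proportion of $f\in f^*+V(D')$ with $\phi(\jet f)\equiv0\pmod\varpi$ is at most $q^{-r}\deg\phi$.
\end{lemma}

\begin{proof}
By Riemann--Roch and Lemma~\ref{lem:taylor}, the reduction of $\jet f$ is uniformly distributed in $V_k(\bF_v)$. Apply the Schwartz--Zippel bound.
\end{proof}

\begin{lemma}\label{lem:minkowski}
Let $\cG$ be a vector bundle on $C$ whose line subbundles have degree at most $\lambda$. There is a divisor $Z$ supported on $S$, with $\deg Z\leq\lambda+O(1)$, such that $\cG^\vee(Z)$ is generically generated by global sections. The constant depends only on $C$ and $S$.
\end{lemma}

\begin{proof}
Fix $v\in S$, and let $Z$ be the smallest multiple of $v$ with $\deg(Z-v)>\lambda+2g_C-2$. Serre duality gives $H^1(\cG^\vee(Z-v))=0$. Thus global sections generate the fibre of $\cG^\vee(Z)$ at $v$.
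\end{proof}

\section{The module of jet differentials}\label{sec:module}

The \emph{degree} of a finitely generated graded $R$-module is defined by additivity along a finite graded free resolution, starting from $\deg R(b)=b$. For a graded free module $F=\bigoplus_iR(b_i)$ we put $\|F\|=\sum_i\max(b_i,0)$. The goal of this section is the following statement, in which the divisor $D$ plays no role.

\begin{proposition}\label{prop:module}
Let $\eps>0$. There exist integers $k,s\geq1$ and:
\begin{itemize}
\item a finitely generated graded $R$-module $\cE$, concentrated in weights $\geq0$;
\item a finite decreasing filtration $(\cE^\ell)$, from $\cE$ to $0$, by graded submodules, whose indices are divided into \emph{good} and \emph{bad} ones;
\item graded injections $\iota_\ell\colon\cE^\ell/\cE^{>\ell}\to F_\ell$ into graded free modules of finite rank;
\item a graded $R$-linear map $\omega\mapsto\tilde\omega$ from $\cE$ to a finite sum of copies of $H^0(\cX_k,\fc^{4s}\cK^{-s})$,
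\end{itemize}
with the following two properties.
\begin{enumerate}
\item[(a)] We have $\deg\cE>\sum_{\ell\text{ bad}}\|F_\ell\|$.
\item[(b)] Let $\mathbf x\in\cX_k(K)$ be based at a point of a smooth fibre outside $\Sigma$, and let $\ff\in V_k(K)$ be its image. If $\ell$ is good, $\omega\in\cE^\ell\otimes K$ and $\iota_\ell(\omega)(\ff)\neq0$, then some component of $\tilde\omega$ vanishes at $\mathbf x$ to order at most $(1+\eps)s$.
\end{enumerate}
\end{proposition}

\subsection{The construction}
Let $U\subset V_k$ be the set of jets $\ff=(f^{(0)},\dots,f^{(k)})$ such that the fibre over $f^{(0)}$ is a curve and, at each of its points, $f^{(1)}$ and the image of $d\pi$ span $V$. This set is open and $\Gm$-invariant, and it contains all jets lying over smooth fibres. On a reduced curve with planar singularities, $d\pi$ has corank one at finitely many points and is surjective elsewhere. There the condition only excludes finitely many hyperplanes for $f^{(1)}$. Hence $V_k\setminus U$ has codimension at least two.

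Let $\cZ$ be the pullback of $\cX$ along
\[
U\times\bA^1\lra V,\qquad(\ff,u)\longmapsto\sum_jf^{(j)}u^j,
\]
and let $Y=\cX\times_VU$ be the locus $u=0$ in $\cZ$. The variety $Y$ is smooth. By the definition of $U$, the map $\cZ\to U$ is smooth of relative dimension two along $Y$. Write $\Omega$ for the restriction to $Y$ of its relative cotangent bundle, with logarithmic poles along $\Sigma$. Then $\det\Omega\cong\cK$, and the zero scheme of the section $du$ is defined by $\fc$. On the blow-up $Y'\to Y$ of $\fc$, with exceptional divisor $\Gamma$, we obtain an exact sequence of vector bundles
\begin{equation}\label{eq:flag}
0\lra\cO(\Gamma)\overset{du}{\lra}\Omega\lra\cK(-\Gamma)\lra0.
\end{equation}

The relative logarithmic $k$-jets of $\cZ\to U$ based on $Y$ form the spectrum of an $\cO_Y$-algebra $\bigoplus_mE_m$. Here $E_m$ is the locally free summand of \emph{jet degree} $m$, a variable $y^{(j)}$ having jet degree $j$. If we filter this algebra by the powers of the ideal of constant jets, the associated graded algebra is $\Sym(\Omega^{\oplus k})$.

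On $Y'$ we refine this filtration using \eqref{eq:flag}. The graded pieces of $E_m$ are then line bundles, indexed by the tuples
\[
\ell=(\ell_{1j},\ell_{2j})_{1\leq j\leq k}\in\mathbb Z_{\geq0}^{2k}\quad\text{with}\quad\sum_jj(\ell_{1j}+\ell_{2j})=m.
\]
Put $\ell_i=\sum_j\ell_{ij}$. The indices are ordered first by $\ell_1+\ell_2$, then by $\ell_1$, then arbitrarily. In relative coordinates $(u,y)$ away from $\Gamma$ and $\Sigma$, the step of index $\ell$ is spanned by the monomial
\begin{equation}\label{eq:monomial}
\prod_{j=1}^k\big(u^{(j)}\big)^{\ell_{1j}}\big(y^{(j)}\big)^{\ell_{2j}}
\end{equation}
and those of larger index. The graded piece of index $\ell$ of $E_m\otimes\cK^{-s}$ is
\[
L_\ell=\cK^\nu(\nu'\Gamma),\qquad\text{where }\nu=\ell_2-s\text{ and }\nu'=\ell_1-\ell_2.
\]
We abbreviate $\beta_\ell=(1+|\nu|+|\nu'|)(1+|\nu'|)$. As $Y$ is normal, the graded module
\[
\cE':=H^0(Y,E_m\otimes\cK^{-s})=H^0(Y',E_m\otimes\cK^{-s})
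\]
inherits a filtration whose graded pieces embed in the modules $H^0(Y',L_\ell)$.

Multiplication by $\Delta^{|\nu'|}$ embeds $H^0(Y',L_\ell)$ in $H^0(Y,\cK^\nu)$. By Lemma~\ref{lem:hull}, the sheaf $\pi_*\cK^\nu$ embeds in a graded free sheaf with $O(1+|\nu|)$ generators, of weights $O(1+|\nu|)$. We pull this embedding back to $U$ and use $H^0(U,\cO)=R$. This gives the injections $\iota_\ell$, with
\begin{equation}\label{eq:hull}
\|F_\ell\|=O(\nu^2+\beta_\ell)
\end{equation}
uniformly in $k$, $m$ and $s$. In particular $\cE'$ is finitely generated.

\subsection{The degree}

\begin{lemma}\label{lem:degree}
There are constants $\gamma,c>0$, independent of $k$, $m$ and $s$, such that
\[
\deg\cE'\geq\sum_\ell\big(\gamma\nu^2-c\beta_\ell-c\nu^2\mathbf 1_{\nu\leq1}\big).
\]
\end{lemma}

\begin{proof}
Substitute for each $f_i^{(j)}$ a binary form of degree $w_i$ with indeterminate coefficients. This defines a flat morphism $\Lambda\to[V_k/\Gm]$, where $\Lambda$ is a projective line over a purely transcendental extension of $\bF$. It misses every invariant closed subset of codimension two. It pulls $R(b)$ back to $\cO(b)$, so the degree of a graded module is the degree of its pullback to $\Lambda$.

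Let $\varphi\colon Y'_\Lambda\to\Lambda$ be the base change of $Y'$. Up to extension of scalars, the integral projective surface $Y'_\Lambda$ and its line bundles $\cK$ and $\cO(\Gamma)$ do not depend on $k$. The bundle $\cK\otimes\varphi^*\cO(-1)$ is globally generated outside $\Sigma$, and $\cK$ is trivial on $\Sigma$ by the residue. Hence $\cK$ is nef, and $(\cK\cdot\cK)\geq(\cK\cdot\varphi^*\cO(1))>0$. Put $\gamma=(\cK\cdot\cK)/2$.

Let $\cG$ be the pullback of $E_m\otimes\cK^{-s}$ to $Y'_\Lambda$. By flat base change, $\cE'$ pulls back to $\varphi_*\cG$. The Leray spectral sequence gives
\[
\deg\cE'+\rk\cE'=\chi(\cG)+\chi(R^1\varphi_*\cG)\geq\chi(\cG)-h^2(\cG)\geq\sum_\ell\big(\chi(L_\ell)-h^2(L_\ell)\big).
\]
The Euler characteristic $\chi(L_\ell)$ is a quadratic polynomial in $(\nu,\nu')$, and equals $\gamma\nu^2+O(\beta_\ell)$. We always have $h^2(L_\ell)=O(\nu^2+\beta_\ell)$, because cohomology grows at most quadratically on a surface. If $\nu\geq2$, then $R^1\varphi_*L_\ell$ is torsion and $h^2(L_\ell)=0$. Finally, restricting to the generic fibre gives $\rk\cE'\leq\sum_\ell O(1+|\nu|)$.
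\end{proof}

Let $\chi_0$ be the degree of $\cK$ on a smooth fibre. By Lemma~\ref{lem:degree}, the bound \eqref{eq:hull} and Lemma~\ref{lem:parameters}, we can choose $k$, $m$, $s$ and an integer $n$ such that
\begin{equation}\label{eq:choice}
2n(1+\chi_0)\leq\eps s\qquad\text{and}\qquad\deg\cE'>\sum_{\ell\,:\,\nu\notin[2,2n]}\|F_\ell\|.
\end{equation}
We call $\ell$ \emph{good} if $2\leq\nu\leq2n$.

\subsection{The order of vanishing}

\begin{proof}[Proof of Proposition~\ref{prop:module}]
Let $x(\theta)$ be a point of $\cX_k$ above $\ff\in U$, and let $\phi(\theta)=\phi_1\theta+\dots+\phi_k\theta^k$. Setting $u=\phi(\theta)$ and $x=x(\phi(\theta))$ gives a logarithmic jet of the surface $\cZ_\ff$. The value of $\omega\in\cE'$ on this jet is a polynomial of degree at most $m$ in the $\phi_j$. We let $\tilde\omega$ be the list of its coefficients, which are sections of $\cK^{-s}$ on the preimage of $U$ in $\cX_k$.

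Let $I\subset R$ be the ideal of $V_k\setminus U$. If a jet is based at a critical point of $\pi$, then $f^{(1)}$ lies in the image of $d\pi$ at that point, so the jet maps outside $U$. Thus a power of $I\cO_{\cX_k}$ lies in $\fc\cO_{\cX_k}$. As $\cE'$ is finitely generated, for $b$ large the components of $\tilde\omega$ extend to sections of $\fc^{4s}\cK^{-s}$ on $\cX_k$ for all $\omega\in I^b\cE'$. Define $\cE=(I^b\cE')_{\geq0}$, with the induced filtration. It agrees with $\cE'$ outside codimension two, so it has the same degree, and (a) follows from \eqref{eq:choice}.

We turn to (b). Let $X$ be the smooth fibre in question, so that $Y'=Y$ along $X$. The restriction $\omega|_X$ lies in the step of index $\ell$, and has an image $\bar\omega\in H^0(X,\cK^\nu)$. As $\nu\geq2$, the formation of $\pi_*\cK^\nu$ commutes with restriction to $X$. The hypothesis $\iota_\ell(\omega)(\ff)\neq0$ therefore implies that $\bar\omega\neq0$. Hence $\bar\omega$ vanishes to order at most $\nu\chi_0$ at the base point of $\mathbf x$.

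The jets in $\cX_k$ above $\ff$ are the jets of $\cZ_\ff$ with $u(\theta)=\theta$. Choose coordinates $(u,y)$ on $\cZ_\ff$ at the base point. After subtracting a polynomial in $u$ from $y$, we may assume that $\mathbf x$ is the jet $y(\theta)=0$. Write $\omega|_X$ as a polynomial in the $u^{(j)}$ and $y^{(j)}$, $j\geq1$, with coefficients in $K[[y^{(0)}]]$. The coefficient of the monomial \eqref{eq:monomial} is $\bar\omega$. So $\omega|_X$ contains a term whose total degree in $y^{(0)},\dots,y^{(k)}$ is at most
\[
\ell_2+\nu\chi_0\leq s+2n(1+\chi_0)\leq(1+\eps)s.
\]
To compute $\tilde\omega$ above $\ff$, we replace $u^{(j)}$ with $\phi_j$ and $y(\theta)$ with $y(\phi(\theta))$. The second substitution is an invertible linear change of the $y^{(j)}$ over $K(\phi_1,\dots,\phi_k)$, so it preserves the order in these variables. Some component of $\tilde\omega$ thus has order at most $(1+\eps)s$ at $\mathbf x$, even after restriction to the fibre above $\ff$.
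\end{proof}

\section{Statement of the main theorem}\label{sec:statement}

\subsection{The invariants of a point}
Let $D$ be supported on $S$, of degree $h>0$. Let $f\in V(D)$ be such that $\cX_f$ is smooth, and let $P\in\cX_f(K)$ lie outside $\Sigma$. At each place $v$, the translate $\varpi^{D_v}\cdot f$ under the action of $\Gm$ is integral. By properness, so is $\varpi^{D_v}\cdot P$. These points glue to a morphism
\[
P\colon C\lra[\cX/\Gm].
\]
An equivariant sheaf $\cG$ on $\cX$ thus has a pullback $P^*\cG$ on $C$, and a section of $\cG$ of weight $w$ pulls back to a section of $(P^*\cG)(wD)$.

\begin{definition}
The point $P$ is \emph{integral} if the divisor $P^*\Sigma$ is supported on $S$. We put $\kappa(P)=\deg P^*\cK$, and we let $\lambda(P)$ be the largest degree of a line subbundle of $P^*\Omega_\cX(\log\Sigma)$.
\end{definition}

When $\Sigma$ is empty, every rational point is integral. Some section of $\cK$ of negative weight is non-zero at $P$, so we always have
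\begin{equation}\label{eq:kappa}
\kappa(P)\geq h.
\end{equation}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $(\cX,\Sigma)\to V$ be an admissible family and let $\eps>0$. For almost all $f$, the curve $\cX_f$ is smooth and each of its integral points satisfies $\lambda(P)\geq(1-\eps)\kappa(P)$.
\end{theorem}

\section{Proof of the main theorem}\label{sec:proof}

Fix $0<\eps\leq1/3$ and the data of Proposition~\ref{prop:module}. Let $r$ be an integer such that both $r$ and $h/r$ are large, and choose distinct places $v_1,v_2,v_3\notin S$ of degree $r$. Implied constants will not depend on $D$, $r$, $f$ or $P$.

Put $M=\lfloor h/r\rfloor-3k-2$. A \emph{modulus} is a divisor $G=G_{v_1}v_1+G_{v_2}v_2$ whose two coefficients are positive with sum $M$. We set $G^+=G+k(v_1+v_2)$, so that
\begin{equation}\label{eq:modulus}
(k+2)r\leq h-\deg G^+\leq(k+3)r.
\end{equation}
For $f\in V(D)$ and $v\in\{v_1,v_2\}$, let $(\jet f)_{ij}$ be the coordinates of $\jet f$, and consider the polynomial ring
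\[
R_{f,v}:=\cO_v\Big[\varpi^{-w_iG_v}\big(f_i^{(j)}-(\jet f)_{ij}\big)\Big]\subset R\otimes K.
\]
By Lemma~\ref{lem:taylor}, it only depends on the class of $f$ modulo $V(D-G^+)$. We call $\omega\in\cE\otimes K$ \emph{adapted to $f$} if:
\begin{itemize}
\item for each $b$, its part of weight $b$ is a section of $\cE_b\otimes\cO(-bD)$ outside $\{v_1,v_2\}$;
\item it belongs to $R_{f,v}\cdot\cE$ for $v=v_1,v_2$.
\end{itemize}

There are two steps. In Section~\ref{sec:auxiliary} we construct the auxiliary function:

\begin{proposition}\label{prop:auxiliary}
There is an integer $\delta$, depending only on the data of Proposition~\ref{prop:module}, with the following property. Let $G$ be a modulus. For all $f\in V(D)$ outside a set of proportion $O(q^{-r})$, the value $\Delta(f)$ is a unit at $v_1$ and $v_2$, and there exist a good index $\ell$ and an $\omega\in\cE^\ell_{\leq\delta}\otimes K$ adapted to $f$ such that $\iota_\ell(\omega)(\jet f)\neq0$.
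\end{proposition}

Let $f$ be as in this proposition and let $P$ be an integral point of $\cX_f$. Let $\sum_v\tau_vv$ be the divisor defined by the pullback of $\fc$, and let $\tau$ be its degree. For an effective divisor $H$ supported on $\{v_1,v_2\}$, put
\[
\Omega_H:=P^*\Omega_\cX(\log\Sigma)+\sum_i\cO\big(w_i(H-D)\big)\,df_i.
\]
As $\pi$ is smooth along $P$ at $v_1$ and $v_2$, there is an exact sequence
\begin{equation}\label{eq:cotangent}
0\lra\bigoplus_i\cO\big(w_i(H-D)\big)\lra\Omega_H\lra P^*\Omega_{\cX/V}(\log\Sigma)\lra0.
\end{equation}
Its last term has rank one and degree $\kappa(P)$, and the torsion subsheaf of that term has degree $\tau$. In Section~\ref{sec:taylor} we show:

\begin{proposition}\label{prop:subbundle}
The bundle $\Omega_{G^+}$ has a line subbundle of degree at least
\[
\frac{\kappa(P)}{1+\eps}+\tau-O(1).
\]
\end{proposition}

\subsection{The auxiliary function}\label{sec:auxiliary}

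\begin{proof}[Proof of Proposition~\ref{prop:auxiliary}]
Let $\rho$ be the rank of $\cE$. We choose $\delta$ so that
\begin{equation}\label{eq:delta}
\sum_{a=1}^\delta\big(\dim\cE_{<a}-\rho\dim R_{<a}\big)\geq1+\sum_{R(b)}\max(b,0)\dim R_{\leq\delta+b},
\end{equation}
where the last sum runs over the summands of the $F_\ell$ with $\ell$ bad. To see that this is possible, divide both sides by $\dim R_{\leq\delta}$ and let $\delta\to\infty$. The left-hand side tends to $\deg\cE$, as one checks on the modules $R(b)$ and extends by additivity. The right-hand side tends to $\sum_{\ell\text{ bad}}\|F_\ell\|$, which is smaller.

Let $\Phi\in R$ be a non-zero multiple of $\Delta$ such that all the $\cE^\ell/\cE^{>\ell}$ become free over $R[1/\Phi]$. By Lemma~\ref{lem:SZ}, the value $\Phi(\jet f)$ is a unit at $v_1$ and $v_2$ outside a set of proportion $O(q^{-r})$. This condition only depends on the class of $f$ modulo $V(D-G^+)$. We fix a class satisfying it, with representative $f^*$.

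\smallskip\noindent\emph{A lower bound for the adapted elements.}
For $v\in\{v_1,v_2\}$, let $\fm_a\subset R\otimes\cO_v$ be the ideal generated by the monomials of weight at least $a$ in the differences $f_i^{(j)}-(\jet f^*)_{ij}$. The element $\Phi$ is invertible modulo $\fm_a$, so $(\cE\otimes\cO_v)/\fm_a\cE$ is free over $\cO_v$ of rank $\rho\dim R_{<a}$. Hence
\[
N_a:=(\cE_{\leq\delta}\otimes\cO_v)\cap\fm_a\cE
\]
is saturated in $N_0=\cE_{\leq\delta}\otimes\cO_v$, of rank at least $\dim\cE_{\leq\delta}-\rho\dim R_{<a}$. The lattice $\sum_{a=0}^\delta\varpi^{-aG_v}N_a$ lies in $R_{f^*,v}\cdot\cE$, and it contains $N_0$ with colength $G_v\sum_{a=1}^\delta\rk N_a$.

Let $\cW$ be the vector bundle which has these two lattices as stalks and equals $\bigoplus_{b\leq\delta}\cE_b\otimes\cO(-bD)$ elsewhere. Its global sections are adapted to every $f$ in the class of $f^*$. We have $\deg G=h-O(r)$ and
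\[
\sum_{b\leq\delta}b\dim\cE_b=\sum_{a=1}^\delta\big(\dim\cE_{\leq\delta}-\dim\cE_{<a}\big).
\]
Riemann--Roch therefore gives
\begin{equation}\label{eq:lower}
h^0(\cW)\geq h\sum_{a=1}^\delta\big(\dim\cE_{<a}-\rho\dim R_{<a}\big)-O(r).
\end{equation}

\smallskip\noindent\emph{An upper bound for the bad indices.}
Let $\omega\in H^0(\cW)\cap(\cE^\ell\otimes K)$, and let $\phi\in R_{\leq\delta+b}\otimes K$ be the component of $\iota_\ell(\omega)$ in a summand $R(b)$. Outside $\{v_1,v_2\}$, the coefficient in $\phi$ of a monomial of weight $a$ is a section of $\cO((b-a)D)$.

Let now $v\in\{v_1,v_2\}$. After inverting $\Phi$, the submodule $\cE^\ell$ is a direct summand of $\cE$, so $\iota_\ell$ extends to $\cE$. Thus $\Phi^c\phi\in R_{f^*,v}$ for some $c$. Modulo $\varpi R_{f^*,v}$, the element $\Phi$ is a non-zero constant, and Gauss's lemma gives $\phi\in R_{f^*,v}$.

Consequently, if $a$ is the largest weight occurring in $\phi$, the coefficients of weight $a$ are global sections of $\cO((b-a)D+aG)$. This line bundle has degree at most $bh$. Filtering by the largest weight, we see that the possible $\phi$ form a space of dimension at most
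\[
\big(\max(b,0)h+1\big)\dim R_{\leq\delta+b}.
\]

\smallskip\noindent\emph{Conclusion.}
Filter $H^0(\cW)$ by the subspaces $\cE^\ell\otimes K$. By the last bound, \eqref{eq:delta} and \eqref{eq:lower}, the graded pieces of good index have total dimension at least $h-O(r)>0$. So there exist a good $\ell$ and an $\omega\in H^0(\cW)\cap(\cE^\ell\otimes K)$ with $\iota_\ell(\omega)\neq0$. Take a non-zero component of $\iota_\ell(\omega)$, and scale it to be integral with non-zero reduction at $v_3$. Its degree is $O(1)$. By \eqref{eq:modulus}, Lemma~\ref{lem:SZ} applies at $v_3$ with $D'=D-G^+$. Hence this component vanishes at $\jet f$ for a proportion $O(q^{-r})$ of the class.
\end{proof}

\subsection{The first non-zero Taylor coefficient}\label{sec:taylor}

\begin{proof}[Proof of Proposition~\ref{prop:subbundle}]
Let $\lambda'$ be the largest degree of a line subbundle of $\Omega_{G^+}$. By Lemma~\ref{lem:minkowski}, the $K$-vector space $T_P\cX$ has a basis $\xi_0,\dots,\xi_N$ made of global sections of $\Omega_{G^+}^\vee(Z)$, where $Z$ is supported on $S$ and $\deg Z\leq\lambda'+O(1)$. Take $\omega$ as in Proposition~\ref{prop:auxiliary}. By Proposition~\ref{prop:module}(b), some component $\omega_0$ of $\tilde\omega$ has order $\mu\leq(1+\eps)s$ at $\jet P$.

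By a \emph{chart} we mean a $K[[\sigma_0,\dots,\sigma_N]]$-point $\psi$ of $\cX$ with $\psi(0)=P$ and first partial derivatives $\xi_0,\dots,\xi_N$. Apply $\jet$ to its coefficients and substitute $\sigma_a=\sum_j\sigma_{aj}\theta^j$. We obtain a $K[[\sigma_{aj}]]$-point $\jet\psi$ of $\cX_k$. Its first partial derivatives are the vectors $\theta^j\jet\xi_a$, which form a basis of the tangent space at $\jet P$. Therefore $\omega_0(\jet\psi)$ has order exactly $\mu$, and its part of degree $\mu$ does not depend on the chart.

Choose a non-zero coefficient $\alpha$ of that part. It is a rational section of $P^*\cK^{-s}$. We bound its order at each place, using a chart suited to that place.

\smallskip\noindent\emph{Places outside $S\cup\{v_1,v_2\}$.}
The point $P$ and the vectors $\xi_a$ are defined over $\cO_v$, and $P$ avoids $\Sigma$. By smoothness we can choose $\psi$ over $\cO_v$, and then $\jet\psi$ is also defined over $\cO_v$. The ideal $\fc$ pulls back into $(\varpi^{\tau_v},\sigma_{aj})$. Hence
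\[
\ord_v\alpha\geq(4s-\mu)\tau_v\geq2s\tau_v.
\]

\smallskip\noindent\emph{The places $v_1$ and $v_2$.}
Here $\pi$ is smooth along $P$. We can thus choose $\psi$ over $\cO_v$ with $\pi\circ\psi=f+\sum_a\sigma_a\,d\pi(\xi_a)$. By the definition of $\Omega_{G^+}$, the element $df_i(\xi_a)$ is divisible by $\varpi^{w_i(G_v+k)}$. By Lemma~\ref{lem:taylor}, its image under $\jet$ is divisible by $\varpi^{w_iG_v}$. So evaluation at $\jet\psi$ maps $R_{f,v}$ into $\cO_v[[\sigma_{aj}]]$. As $\omega$ is adapted to $f$, we get $\ord_v\alpha\geq0=2s\tau_v$.

\smallskip\noindent\emph{Places in $S$.}
The point $\varpi^{D_v}\cdot P$ is defined over $\cO_v$, and the translates of the $\varpi^{Z_v}\xi_a$ are integral logarithmic tangent vectors at it. Using \'etale coordinates which include a local equation of $\Sigma$, choose $\psi$ so that
\[
\psi'(\sigma):=\varpi^{D_v}\cdot\psi(\varpi^{Z_v}\sigma)
\]
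is defined over $\cO_v$ and pulls that equation back to a non-zero constant times a unit. By Lemma~\ref{lem:taylor}(2), $\jet_v\psi'$ is an $\cO_v[[\sigma_{aj}]]$-point of $\cX_k$.

The ratios $\jet_v(\varpi^{D_v})/\varpi^{D_v}$ and $\jet_v(\varpi^{Z_v})/\varpi^{Z_v}$ are units of $\cO_v[\theta]$. We remove the first by the action of $J_k\Gm$, and the second by an invertible $\cO_v$-linear change of the $\sigma_{aj}$. It follows that $\jet\psi$ becomes defined over $\cO_v$ after three scalings:
\[
\theta\mapsto\varpi^c\theta,\qquad\sigma_{aj}\mapsto\varpi^{Z_v-cj}\sigma_{aj},\qquad\text{and the action of }\varpi^{D_v}\in\Gm.
\]
The first scaling costs $O(1)$. Indeed, the components attached to elements of $\cE_{\leq\delta}$ lie in a fixed finite-dimensional space of sections of $\fc^{4s}\cK^{-s}$, which we may take to be stable under scaling $\theta$. The second scaling changes the order of a coefficient of degree $\mu$ by $\mu Z_v+O(1)$. The third multiplies the part of weight $b$ by $\varpi^{bD_v}$, and this factor already divides the corresponding coefficients of $\omega$. Treating $\fc$ as in the first case, we find
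\[
\ord_v\alpha\geq2s\tau_v-\mu Z_v-O(1).
\]

\smallskip
Summing over all places gives $-s\kappa(P)\geq2s\tau-\mu\deg Z-O(1)$. By \eqref{eq:kappa}, this forces $\mu\deg Z>0$ for $h$ large. As $\mu\leq(1+\eps)s$, we conclude that
\[
\lambda'\geq\deg Z-O(1)\geq\frac{\kappa(P)+2\tau}{1+\eps}-O(1).\qedhere
\]
\end{proof}

\subsection{Varying the modulus}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J=8\max_iw_i$. For $0\leq j\leq J$, let $G_j$ be the modulus whose coefficient at $v_1$ is $1+\lfloor j(M-2)/J\rfloor$. Outside a set of proportion $O(q^{-r})$, the conclusion of Proposition~\ref{prop:auxiliary} holds for all the $G_j$ at once. Fix such an $f$ and an integral point $P$, and write $\kappa=\kappa(P)$. Proposition~\ref{prop:subbundle} gives line subbundles $\cL_j\subset\Omega_{G_j^+}$ with
\[
\deg\cL_j\geq\frac{\kappa}{1+\eps}+\tau-O(1)\geq\frac34\kappa+\tau-O(1).
\]

We claim that they all have the same generic fibre. By \eqref{eq:modulus}, the divisor $H=\max(G_j^+,G_{j+1}^+)$ has degree at most $h+h/J$. Each summand of the first term of \eqref{eq:cotangent} then has degree at most $h/8$. Any subsheaf of the last term has degree at most $\max(\kappa,\tau)$. So a rank two subsheaf of $\Omega_H$ has degree at most $h/4+\kappa+\tau$. By \eqref{eq:kappa}, this is less than $\deg\cL_j+\deg\cL_{j+1}$, which proves the claim.

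The common generic fibre does not lie in the span of the $df_i$. Otherwise \eqref{eq:cotangent} would give $\deg\cL_0\leq\tau$, because $\deg G_0^+\leq h$. Hence the line bundle $\cL_0+\cL_J$ injects into the last term of \eqref{eq:cotangent}, and its degree is at most $\kappa$. Therefore
\[
\deg(\cL_0\cap\cL_J)\geq\frac{2\kappa}{1+\eps}-\kappa-O(1)\geq(1-2\eps)\kappa-O(1).
\]
This intersection lies in $\Omega_H$ for $H=\min(G_0^+,G_J^+)=(k+1)(v_1+v_2)$. The quotient of $\Omega_H$ by $P^*\Omega_\cX(\log\Sigma)$ has degree $O(r)$, so
\[
\lambda(P)\geq(1-2\eps)\kappa-O(r).
\]
Take $r=\lfloor2\eta h\rfloor$ with $\eta>0$ small enough. For $h$ large, we get $\lambda(P)\geq(1-3\eps)\kappa$ outside a set of proportion at most $q^{-\eta h}$. As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Rational points}\label{sec:rational}

It remains to bound $\lambda(P)$ from above in each family. We argue dually, with a quotient line bundle $Q$ of $P^*T_\cX(-\log\Sigma)$ of degree $-\lambda(P)$. When we pass to a finite extension of $K$, we divide degrees by the degree of the extension. At each place we tacitly translate by $\varpi^{D_v}$, so that the coefficients of the equation are integral.

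\subsection{Plane curves}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $\cX\subset V\times\bP^2$ be the universal curve, with $\Sigma=\emptyset$. It is a vector bundle over $\bP^2$, and the non-reduced forms have codimension at least two. The bundle $\cK$ is $\cO(d-3)$, generated by sections of weight $-1$. The family is thus admissible. If $P\colon C\to\bP^2$ has degree $e$, then $\kappa(P)=(d-3)e+h$.

Suppose that $\lambda(P)>0$. The vector fields of the action of $\mathrm{GL}_3$ on $\cX$ have weight $0$, so they map to zero in $Q$. They span the tangent space of $\bP^2$, so $Q$ receives a non-zero map from $P^*T_{\cX/\bP^2}$, the bundle of forms vanishing at $P$.

Let $\cM\subset\cO^3$ be the bundle of linear forms vanishing at $P$. It has rank two and degree $-e$. Multiplication by a suitable monomial of degree $d-1$ gives a non-zero map $\cM(D)\to Q$. Its kernel is $\cL(D)$, for a line subbundle $\cL\subset\cM$ of some degree $-b$. Thus
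\[
-\lambda(P)\geq b-e+h.
\]
The subbundle $\cL$ defines a family of lines through $P$, that is, a ruled surface in $C\times\bP^2$. On this surface, the hyperplane class is nef and has self-intersection $b$. As $\cX_f$ is smooth, $f$ cuts out an effective divisor on the surface, and this divisor contains the section $P$. Intersecting with the hyperplane class gives $e\leq db+h$. Altogether,
\[
\lambda(P)\leq(1-1/d)(e-h)\leq(1-1/d)\kappa(P).
\]
The bound $\lambda(P)\leq(1-1/d)\kappa(P)$ also holds if $\lambda(P)\leq0$. We conclude by Theorem~\ref{thm:main} with $\eps<1/d$.
\end{proof}

\subsection{Hyperelliptic curves}
Let $q$ be odd and $g\geq1$. Let $\cX$ be the standard compactification of
\[
y^2=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1},
\]
where $x$ and $y$ have weights $2$ and $2g+1$. The complement of the section $\infty$ is an affine space with coordinates $x,y,a_1,\dots,a_{2g}$. A local equation of $\infty$ is $z=x^g/y$.

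\begin{lemma}\label{lem:roots}
Let $P\neq\infty$ be a point of a smooth fibre, and let $e=\deg P^*\infty$. Every line subbundle of $P^*\Omega_\cX(\log\infty)$ has degree at most $e-h$.
\end{lemma}

\begin{proof}
If $y=0$, then $x$ is a root of a monic integral polynomial at every place, so $e=0$. The bundle is then a sum of line bundles $\cO(-wD)$ with $w\geq2$, and the claim is clear.

If $y\neq0$, pass to the splitting field and write $y^2=\prod_i(x-b_i)$. The functions $x,b_1,\dots,b_{2g+1}$ are \'etale coordinates at $P$. Consider the basis of tangent vectors
\[
\xi_0=\partial_x+\sum_i\partial_{b_i},\qquad\xi_i=\partial_{b_i}\quad(1\leq i\leq2g+1).
\]
They all have weight $-2$. Their values on $x$ and on the $a_j$ are integral, and
\[
\xi_0y=0,\qquad\xi_iy=-\frac{y}{2(x-b_i)},\qquad\frac{\xi_0z}{z}=\frac gx,\qquad\frac{\xi_iz}{z}=\frac1{2(x-b_i)}.
\]
At a pole of $x$, they are thus all integral logarithmic vectors. At any other place, $\xi_0$ is integral, and $x-b_i$ divides $y^2$. There the order of the pole of $\xi_i$ is at most half the order of vanishing of $x-b_i$.

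Now $x-b_i$ is a non-zero section of $\cO(2D+2P^*\infty)$. So each vector of the basis is a rational section of $P^*T_\cX(-\log\infty)(-2D)$ with at most $h+e$ poles. One of them is non-zero in any given quotient line bundle $Q$, which gives $\deg Q-2h\geq-(h+e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
(1) For $g\geq2$, the family above is admissible with $\Sigma=\emptyset$. Indeed, $\cK$ is generated by the forms $x^idx/y$ with $0\leq i<g$, which have negative weight. The form $dx/y$ has weight $1-2g$ and divisor $(2g-2)\infty$. So for $P\neq\infty$ we have $\kappa(P)=(2g-1)h+(2g-2)e$, and Lemma~\ref{lem:roots} gives $\lambda(P)\leq\kappa(P)/2$. Apply Theorem~\ref{thm:main}.

(2) The space $H^0(\cO(D))$ has bounded index in $H^0(\cO(2\lceil D/2\rceil))$. We may therefore give weight $2$ to the coefficients of $f$, and weight $1$ to $y$. Let $\cX$ be the locus $y^2=f(x)$ in the total space of $\cO(g+1)$ over $V\times\bP^1$. It is smooth, and its fibres are reduced for $f\neq0$. The bundle $\cK$ is $\cO(g-1)$, generated by sections of weight $-1$. The family is thus admissible. If $x\colon C\to\bP^1$ has degree $e$, then $\kappa(P)=(g-1)e+h$.

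Suppose that $\lambda(P)>0$. Using the action of $\mathrm{GL}_2$ as for plane curves, we see that $Q$ receives a non-zero map from the relative tangent space over $\bP^1$, which is
\[
\big\{(\dot f,\dot y)\mid2y\dot y=\dot f(x)\big\}.
\]
Pass to the splitting field of $f$, and let $X_0,X_1$ be the coordinate linear forms. For each linear factor $l$ of $f$ with $l(x)\neq0$, consider the vectors
\[
\xi_{l,i}=\big(2X_if/l,\ x_iy/l(x)\big),\qquad i=0,1.
\]
As $f$ is squarefree, they span the relative tangent space if $y\neq0$. If $y=0$, they span it together with $(0,1)$. That vector spans a line bundle of positive degree $(g+1)e+h$, which maps to zero in $Q$. In both cases, some $\xi_{l,i}$ is non-zero in $Q$.

Let $\cL\subset\cO^2$ be the line subbundle spanned by $l$, of degree $-b\leq0$. We view $\xi_{l,i}$ as a rational map $\cL^{-1}\to P^*T_\cX$. If $l$ and $x$ are chosen primitive at a place, then $f/l$ is integral and $l(x)$ divides $y^2$. The order of the pole of $\xi_{l,i}$ is thus at most half the order of vanishing of $l(x)$. As $l(x)$ has $b+e$ zeros, we get $-\lambda(P)\geq b-(b+e)/2$. Hence $\lambda(P)\leq e/2\leq\kappa(P)/2$, and Theorem~\ref{thm:main} applies.
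\end{proof}

\section{Integral points on elliptic curves}\label{sec:integral}

Let $q$ be prime to $6$. Let $\cX$ be the Weierstrass family $y^2=x^3+Ax+B$, and let $\Sigma$ be its zero section. The form $dx/y$ has weight $-1$. As a section of $\cK$, it has divisor $\Sigma$. The family is thus admissible, and
\[
\kappa(P)=e+h,\qquad\text{where }e=\deg P^*\Sigma.
\]
Translating $x$ identifies the family of all monic cubics with $\cX\times\bA^1$, so Lemma~\ref{lem:roots} gives
\begin{equation}\label{eq:first}
\lambda(P)\leq e-h.
\end{equation}
This does not suffice when $e$ is much larger than $h$. We obtain a second bound from the quartic form which Mordell attached to a point \cite[Chapter~25]{Mor}.

\begin{lemma}\label{lem:mordell}
We have $\lambda(P)\leq\frac23e+2h$.
\end{lemma}

\begin{proof}
In the coordinates $(x,y,A)$ on $\cX\setminus\Sigma$, consider the vector fields
\[
\Xi=2y\,\partial_x+(3x^2+A)\,\partial_y,\qquad\Theta=\big(2x^2+\tfrac43A\big)\partial_x+3xy\,\partial_y+6B\,\partial_A,
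\]
of weights $1$ and $2$. We have $\Xi B=0$ and $\Theta B=-\frac43A^2$. It follows that $\Xi$, $\Theta$ and the Euler field form a basis wherever $4A^3+27B^2\neq0$. The Euler field is a logarithmic vector field of weight $0$. If it is non-zero in $Q$, then $\lambda(P)\leq0$. We may thus assume that $\Xi$ or $\Theta$ is non-zero in $Q$.

Consider the symmetric tensors
\begin{align*}
\Psi_3&=\Theta^3-3x\,\Theta\,\Xi^2+2y\,\Xi^3,\\
\Psi_4&=\Theta^4-6x\,\Theta^2\Xi^2+8y\,\Theta\,\Xi^3-(3x^2+4A)\,\Xi^4,
\end{align*}
of weights $6$ and $8$. As a binary form, $\Psi_4$ is monic in $\Theta$. Its discriminant is $-2^{12}(4A^3+27B^2)$, and its derivative in $\Theta$ is $4\Psi_3$. Hence, for some $n\in\{3,4\}$, the image of $\Psi_n$ in $Q^n$ is non-zero.

We claim that both tensors have a pole of order at most two along $\Sigma$, as sections of $\Sym T_\cX(-\log\Sigma)$. Let $z=x/y$. Then $x=\zeta z^{-2}$ and $y=\zeta z^{-3}$, where $\zeta=1-Az^4+O(z^6)$. We compute
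\[
\Xi z=-1+O(z^4),\qquad\Theta z=-z^{-1}+O(z^3).
\]
So $W=z^{-1}\Xi$ has a pole of order two as a logarithmic vector field, while $\Theta_0=\Theta-W$ has no pole. Substituting, we find
\begin{align*}
\Psi_3&=\Theta_0^2(\Theta_0+3W)+(1-\zeta)(3\Theta W^2-2W^3),\\
\Psi_4&=\Theta_0^3(\Theta_0+4W)+(1-\zeta)(6\Theta^2W^2-8\Theta W^3)+(3-3\zeta^2-4Az^4)W^4.
\end{align*}
Expand these in $\Theta_0$ and $W$. The coefficients of the terms of degree $2$ or $3$ in $W$ are $O(z^4)$. The coefficient of $W^4$ is
\[
-2(1-\zeta)+3(1-\zeta^2)-4Az^4=O(z^6).
\]
This proves the claim. We obtain a non-zero section of $Q^n(2P^*\Sigma+2nD)$, so $n\lambda(P)\leq2e+2nh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
A solution in $S$-integers is an integral point. Combining \eqref{eq:first} and Lemma~\ref{lem:mordell}, we get
\[
\lambda(P)\leq\tfrac34(e-h)+\tfrac14\big(\tfrac23e+2h\big)\leq\tfrac{11}{12}\kappa(P).
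\]
Apply Theorem~\ref{thm:main} with $\eps<1/12$.
\end{proof}

\appendix

\section{Estimates for the choice of parameters}\label{sec:estimates}

\subsection{Pluricanonical modules}

\begin{lemma}\label{lem:hull}
The graded $\bF[V]$-module $\cR_\nu=H^0(\cX,\cK^\nu)$ embeds in a graded free module with $O(1+|\nu|)$ generators, whose weights are $O(1+|\nu|)$.
\end{lemma}

\begin{proof}
We have $\cR_\nu=0$ for $\nu<0$, and $\cR_0=\bF[V]$. The ring $\cR=\bigoplus_\nu\cR_\nu$ is a finitely generated bigraded domain, of transcendence degree two over $\cR_0$. Choose bihomogeneous elements $z_0,z_1$ which are algebraically independent over $\cR_0$, and put $\cP=\cR_0[z_0,z_1]$.

Let $g_1,\dots,g_p$ be bihomogeneous generators of $\cR$ over $\cR_0$, all with $\nu\geq1$. Each satisfies a bihomogeneous equation over $\cP$. So there is a non-zero bihomogeneous $c\in\cP$ such that all the $cg_i$ are integral over $\cP$. The $\cP$-module $\cP[cg_1,\dots,cg_p]$ is finitely generated and torsion free, and it therefore embeds in a bigraded free $\cP$-module of finite rank. It contains $c^\nu\cR_\nu$, which lies in a single degree $O(\nu)$ for the first grading. In that degree, the free $\cP$-module is a free $\cR_0$-module of the required shape.
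\end{proof}

\subsection{Random monomials}
Recall that, for $\ell=(\ell_{1j},\ell_{2j})_{1\leq j\leq k}$, we write $\nu=\ell_2-s$, $\nu'=\ell_1-\ell_2$ and $\beta_\ell=(1+|\nu|+|\nu'|)(1+|\nu'|)$.

\begin{lemma}\label{lem:parameters}
Let $\gamma,c,\eps'>0$. There are integers $k,s\geq1$, $m\geq0$ and $2\leq n\leq\eps's$ such that
\[
\sum_\ell\big(\gamma\nu^2-c\beta_\ell-c\nu^2\mathbf 1_{\nu\notin[2,2n]}\big)>0,
\]
where the sum runs over the $\ell$ of jet degree $m$.
\end{lemma}

\begin{proof}
Let the $\ell_{ij}$ be independent geometric random variables, with $\ell_{ij}$ taking the value $b\geq0$ with probability proportional to $e^{-jb/k}$. The probability of a tuple $\ell$ only depends on its jet degree. It thus suffices to show that the summand has positive expectation.

For $1\leq j\leq k$ we have
\[
\bE\,\ell_{ij}=\frac1{e^{j/k}-1}\geq\frac k{2j},\qquad\operatorname{Var}\ell_{ij}=\frac1{4\sinh^2(j/2k)}\leq\frac{k^2}{j^2}.
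\]
Hence $\bE\,\ell_1=\bE\,\ell_2\geq\frac12k\log k$ and $\operatorname{Var}\ell_i\leq2k^2$. Put
\[
n=\big\lceil k\sqrt{\log k}\,\big\rceil,\qquad s=\lfloor\bE\,\ell_2\rfloor-n,
\]
so that $n/s\to0$ as $k\to\infty$. Then $\bE\,\nu^2\geq n^2$, while $\bE(\nu-n)^2$ and $\bE\,\nu'^2$ are $O(k^2)$. The Cauchy--Schwarz inequality gives $\bE\,\beta_\ell=O(nk)$. If $\nu\notin[2,2n]$ then $|\nu|\leq3|\nu-n|$, so the last term has expectation $O(k^2)$. The total expectation is at least $\gamma n^2-O(nk)$, which is positive for $k$ large.
\end{proof}

\end{document}
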